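\documentclass[12pt,reqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\e}{\varepsilon}
\newcommand{\pa}{\partial}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\mH}{\mathcal H}
\newcommand{\bs}{\mathbf s}
\newcommand{\be}{\mathbf e}
\renewcommand{\Re}{\mathrm{Re}\,}
\renewcommand{\Im}{\mathrm{Im}\,}

\title{\Large\textbf{Exponentially long existence time\\ for the Kirchhoff equation on tori}}
\author{Claude}
\date{Autonomous unpublished manuscript}

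\begin{document}
\maketitle

\noindent
\emph{Abstract}.
We study the Kirchhoff equation on $\T^d$, $d\ge2$, with data in $H^2\times H^1$.
We prove that solutions of size $\e$ exist at least up to time $\exp(c\,\e^{-1/3})$, with at most polynomial growth of the Sobolev norms, if the Fourier coefficients of the data satisfy a polynomial lower bound.
This condition holds for almost every datum and involves no small divisors.
The previous bounds in dimension $d\ge2$ were $\e^{-4}$ for all data and $\e^{-6}$ for nonresonant data.
A similar result holds for large data close to a superposition of progressive waves.
The proof combines the trace formula for Dirac systems with an approximate Lax equation.

\medskip\noindent
\emph{Keywords}. Kirchhoff equation, quasilinear wave equations, long time existence, trace formulas, random data.

\noindent
\emph{MSC2010}: 35L72, 35L15, 35Q74, 34L40.

\bigskip\noindent
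\emph{Contents.}
\ref{sec:intro} Introduction ---
\ref{sec:var} Complex variables and test oscillators ---
\ref{sec:amp} Bound on the amplification ---
\ref{sec:pvar} Estimates in $p$-variation ---
\ref{sec:lax} The approximate Lax equation ---
\ref{sec:proof} Proof of the theorems.

\section{Introduction}\label{sec:intro}

The subject of this paper is the lifespan of the solutions of the Kirchhoff equation
\begin{equation}\label{K}
\pa_{tt}u-\Big(1+\int_{\T^d}|\nabla u|^2\,dx\Big)\Delta u=0,
\qquad u(0)=\alpha,\quad \pa_tu(0)=\beta .
\end{equation}
The question goes back to Bernstein \cite{Be}. He showed that a string with analytic data vibrates for all times, while for data in $H^2\times H^1$ he obtained only a local solution.
For Sobolev data of size $\e$ on a torus, the local theory gives an existence time $\e^{-2}$.
By normal form methods, Baldi and Haus obtained $\e^{-4}$ for all small data \cite{BH1}, and $\e^{-6}$ for data satisfying nonresonance conditions \cite{BH3}.
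On an interval, Liu and Xiang \cite{LX} reached every power $\e^{-r}$ for most small data.
In dimension $d\ge2$ the linear frequencies $|j|$ come arbitrarily close to each other, and we have found no bound beyond $\e^{-6}$ in the literature, except for the special classes of global solutions recalled in Section \ref{sec:lit}.

We prove that, for $d\ge2$, the existence time is at least $\exp(c\,\e^{-1/3})$ for almost every datum in $H^2\times H^1$ and every small $\e$.
The hypothesis on the datum is explicit: its Fourier coefficients must not be too \emph{small}.

\medskip

We normalize $dx$ to have total mass one.
The mean of $u$ is an affine function of time and decouples, so we work in the spaces $H^s_0$ of real functions with zero mean, with norm $\|u\|_s^2=\sum_{j\ne0}|j|^{2s}|u_j|^2$.
A \emph{solution} on $[0,T]$ is a function $u\in C^0([0,T],H^2_0)\cap C^1([0,T],H^1_0)$ satisfying \eqref{K}.
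By the local theory \cite{AP}, every $(\alpha,\beta)\in H^2_0\times H^1_0$ gives a unique maximal solution, which can be continued as long as $\|u\|_2+\|\pa_tu\|_1$ stays bounded.

Let $\Pi_\nu$ be the projection on the Fourier modes with $|j|=\nu$, and let
\[
\Theta_\nu(\alpha,\beta):=\min_{r\in\R}\|\Pi_\nu(\alpha-r\beta)\|_0
\]
be the size of the part of $\Pi_\nu\alpha$ orthogonal to $\Pi_\nu\beta$.
Given $\sigma\ge3$ and $K\ge2$, we say that $(\alpha,\beta)$ is \emph{$(\sigma,K)$-thick} if
\begin{equation}\label{thick}
\text{for every }\lambda\ge K\text{ there is }\nu\in[\lambda,\lambda+\lambda^{-1/\sigma}]
\text{ such that }\ \Theta_\nu(\alpha,\beta)\ge K^{-1}\nu^{-\sigma}.
\end{equation}
We call $(\alpha,\beta)$ \emph{thick} if this holds for some $\sigma$ and $K$.

\begin{theorem}\label{thm:main}
Let $d\ge2$ and $\sigma\ge3$. There are constants $c,C>0$, depending only on $\sigma$, for which the following holds.
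Let $\e>0$,
\[
T:=\exp(c\,\e^{-1/3}),
\]
and $2\le K\le T$. If $(\alpha,\beta)\in H^2_0\times H^1_0$ is $(\sigma,K)$-thick and
\[
\|\alpha\|_1+\|\beta\|_0\le\e,\qquad \|\alpha\|_2+\|\beta\|_1\le K,
\]
then the solution of \eqref{K} exists on $[0,T]$.
Moreover, for all $s\ge2$ such that $(\alpha,\beta)\in H^s_0\times H^{s-1}_0$, and all $t\in[0,T]$,
\begin{equation}\label{growth}
\|u(t)\|_s+\|\pa_tu(t)\|_{s-1}\le C\big(\|\alpha\|_s+\|\beta\|_{s-1}\big)+(K+t)^{Cs}.
\end{equation}
\end{theorem}

Only the energy norm is required to be small, and the lower bound in \eqref{thick} may be exponentially small in $\e^{-1/3}$.
To draw the consequences, let $(\varphi_k)$ be a real orthonormal basis of $H^0_0$ with $-\Delta\varphi_k=\lambda_k^2\varphi_k$, $\lambda_k\ge1$. Fix $m>2+d/2$ and consider the random function
\[
\chi:=\sum_k\lambda_k^{-m}g_k\varphi_k\in H^2_0,
\]
where the $g_k$ are independent, and either all standard Gaussian or all uniform on $[-1,1]$.

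\begin{corollary}\label{cor}
Let $d\ge2$ and $(\alpha,\beta)\in H^2_0\times H^1_0$.
\begin{itemize}
\item[(i)] If $(\alpha,\beta)$ is thick, there are $\e_0,c,C>0$ such that, for every $\e\in(0,\e_0]$, the solution with data $(\e\alpha,\e\beta)$ exists and satisfies
\[
\|u(t)\|_2+\|\pa_tu(t)\|_1\le C\e(1+t)^C\qquad\text{for }\ 0\le t\le\exp(c\,\e^{-1/3}).
\]
\item[(ii)] The pair $(\alpha+\chi,\beta)$ is thick almost surely.
\item[(iii)] Let the $g_k$ be uniform. There are $\e_0,c>0$, depending only on $m$ and $d$, with the following property. If $\|\alpha\|_2+\|\beta\|_1\le\e\le\e_0$ and $T=\exp(c\,\e^{-1/3})$, then the solution with data $(\alpha+T^{-1/2}\chi,\beta)$ exists on $[0,T]$ with probability at least $1-5T^{-1/2}$.
\end{itemize}
\end{corollary}

By (ii), the conclusion of (i) holds almost surely for Gaussian data with a power law spectrum.
It also holds on a prevalent subset, in the sense of \cite{HSY}, of each space $H^s_0\times H^{s-1}_0$, $s\ge2$ (take $g_k$ uniform and $m>s+d/2$).
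By (iii), \emph{every} small datum acquires an exponentially long lifespan after an exponentially small random perturbation.

\begin{remark}[The role of the dimension]\label{rem:dim}
Let $\lambda\ge1$, $j_1=\lfloor\lambda\rfloor$, $j_2=\lceil(\lambda^2-j_1^2)^{1/2}\rceil$ and $j=(j_1,j_2,0,\dots,0)$.
Then $0\le|j|^2-\lambda^2\le4\sqrt\lambda$, so $\lambda\le|j|\le\lambda+2\lambda^{-1/2}$.
Hence, for $d\ge2$, every interval in \eqref{thick} with $\lambda\ge64$ contains a frequency $|j|$.
For $d=1$ the frequencies are integers and there are no thick data.
\end{remark}

\begin{remark}[Explicit thick data]\label{rem:ex}
A membrane released from rest, $\beta=0$, is thick if $|\alpha_j|\ge|j|^{-\sigma}$ for all large $j$.
Since $\Theta_{|j|}\ge|\Im(\overline{\alpha_j}\beta_j)|/|\beta_j|$, a datum is also thick if $|\Im(\overline{\alpha_j}\beta_j)|\ge|j|^{-\sigma}$ for all large $j$.
\end{remark}

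\begin{remark}[Smooth data]\label{rem:smooth}
Suppose that the lower bound in \eqref{thick} is weakened to $\exp(-(\log\nu)^\kappa)$ with $\kappa>1$, which is compatible with $C^\infty$ regularity.
Then, for small $\e$, the solution with data $(\e\alpha,\e\beta)$ exists up to time $\exp(c\,\e^{-2/(\kappa+5)})$. See Section \ref{sec:proof}.
\end{remark}

\begin{remark}[Other domains]
The proof of Theorem \ref{thm:main} uses nothing about $\T^d$ except the eigenfunction expansion.
It applies to any compact manifold and to any bounded domain with Dirichlet conditions, with spectrally defined norms and with constants depending also on the first positive eigenvalue.
Thick data exist when the gaps between the frequencies are polynomially small. This is the case for all flat tori and rectangular boxes of dimension $d\ge2$.
\end{remark}

\subsection{Strategy of the proof}

For a normal form, the small differences $|j|-|k|$ are an obstacle. Here they are the source of the gain.
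A mode of frequency $\lambda$ and small energy $E$ makes the tension oscillate, and this puts a band of frequencies of width about $\lambda E$ in parametric resonance.
If the band contains other modes of polynomially small size, they grow and absorb the oscillation in a time of order $(\log\lambda)/(\lambda E)$.
The transfer of energy to higher frequencies needs a time of order $1/(\lambda E^2)$.
So one expects the damping to prevail as long as $E\log\lambda$ is small.

This picture is only a guide. The proof consists of the following four steps, where $R$ is a bound for the time and for $K$, and $L=\log R$.

\emph{Reduction to an $L^2$ estimate.}
All the modes solve the same linear system, with a coefficient $q$ that is essentially the time derivative of the tension.
Pohozaev's energy $I\simeq\|u\|_2^2+\|\pa_tu\|_1^2$ satisfies $|\dot I|\lesssim|q|^3$, and $|q|\lesssim\mH\lesssim\e I^{1/2}$, where $\mH\simeq\|u\|_{3/2}^2+\|\pa_tu\|_{1/2}^2$.
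These facts alone give the time $\e^{-4}$. We prove that
\begin{equation}\label{goal}
\int q^2\lesssim R^C+L^3\sup\mH ,
\end{equation}
where the factor in front of $\mH$ grows only logarithmically with time.
This gives $\sup I\lesssim R^C+\e^2L^3\sup I$, and the last term can be absorbed.

\emph{The trace formula.}
The linear system makes sense for every real frequency $\mu$, and we call its solutions \emph{test oscillators}.
If $G(\mu)$ is the logarithm of their amplification, then $\int G\,d\mu$ is a multiple of $\int q^2$.

\emph{No frequency is amplified much.}
The energy is conserved, so a true mode of size $\nu^{-\sigma}$ can only be amplified polynomially.
For thick data, every high frequency $\mu$ is at distance much less than $1/R$ from such a mode. By analyticity in $\mu$, it follows that $G(\mu)\lesssim L$.

\emph{Few frequencies are amplified at all.}
For small energy, \eqref{K} is close to the integrable Kirchhoff--Pohozaev equation, and it satisfies a Lax equation with a source $f$ such that $|f|\lesssim\e^2|q|$.
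We show that $G(\mu)$ is small unless $\mu$ is close to the initial location of the energy, or the Fourier integrals of $f$ at frequency $2\mu$ are too large.
By Plancherel's theorem, the frequencies of the second kind contribute at most $C\e^2L^6\int q^2$ to the trace formula.
This can be absorbed when $\e^2L^6$ is small, which gives \eqref{goal} and explains the exponent $1/3$.

\subsection{Prime integrals and large data}

Baldi and Haus \cite{BH1} observed that each quantity $\Im(\overline{u_j}\,\pa_tu_j)$ is a prime integral of \eqref{K}.
These integrals allow us to leave the small data regime.
Choose signs $\vartheta_j=\pm1$ with $\vartheta_{-j}=-\vartheta_j$. We call $(\alpha^*,\beta^*)\in H^1_0\times H^0_0$ \emph{progressive} if
\begin{equation}\label{prog}
\beta^*_j=-i\gamma_0\vartheta_j|j|\,\alpha^*_j\quad\text{for all }j,\qquad \gamma_0:=(1+\|\alpha^*\|_1^2)^{1/2}.
\end{equation}
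Such data generate the waves $\sum_j\alpha_j^*e^{i(j\cdot x-\gamma_0\vartheta_j|j|t)}$, which have constant tension and arbitrary amplitude.

\begin{theorem}\label{thm:large}
Let $d\ge2$, $\sigma\ge3$ and $B>0$. There are $c,C>0$, depending only on $\sigma$ and $B$, for which the following holds.
Let $0<\e\le\frac12$, $T:=\exp(c\,\e^{-1/6})$ and $\e^{-1}\le K\le T$.
Let $(\alpha^*,\beta^*)$ be progressive, with $\|\alpha^*\|_1\le B$.
If $(\alpha,\beta)$ is $(\sigma,K)$-thick and
\[
\|\alpha-\alpha^*\|_1+\|\beta-\beta^*\|_0\le\e,\qquad\|\alpha\|_2+\|\beta\|_1\le K,
\]
then the solution of \eqref{K} exists on $[0,T]$ and satisfies \eqref{growth}.
\end{theorem}

\subsection{Related literature and open questions}\label{sec:lit}

On $\R^d$, small localized data give global solutions by dispersion \cite{GH,DS}.
On compact domains, global solutions are known for analytic and quasi-analytic data, and for data with very large spectral gaps; see \cite{Man} and the references in \cite{GG1}.
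All these classes are defined by \emph{upper} bounds on the high frequencies, so \eqref{thick} is a condition of the opposite type.
Ghisi and Gobbino \cite{GG1} gave lower bounds of logarithmic type for the lifespan near global solutions.
In \cite{GG2} they obtained blow-up for a forced equation with a specially designed nonlinearity.

The works closest to ours are \cite{BH1,BH3,LX}.
The resonant quintic terms that obstruct the normal form are computed in \cite{BH2}, and they produce the chaotic oscillations of \cite{BGGH}.
For Gevrey and analytic data on an interval, the time obtained in \cite{LX} is $\exp\big(|\log\e|^2/(c\log|\log\e|)\big)$.
Martinez \cite{Mar} proved quintic energy estimates at low regularity.
The results of \cite{BH1,BH3,LX} keep the Sobolev norm of size $\e$, whereas we allow it to grow polynomially.

The ingredients of our proof have the following origins.
The energy $I$ is due to Pohozaev \cite{Po}, who found that it is conserved when the tension is $(a+b\|u\|_1^2)^{-2}$; see also \cite{HM}.
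That equation has infinitely many conservation laws in involution \cite{BM,CKV,BHMP}.
The Lorentz square of our Lax vector plays the role of the generating function of Campos, Killip and Visan \cite{CKV}, and the vector itself has the form familiar from the Neumann system \cite{Mo}.
The trace formula is the classical nonlinear Plancherel identity \cite{TT}; for its use as an a priori estimate in spectral theory see \cite{DK}.
The control of a linear system, for most values of the spectral parameter, by maximal and variational bounds for Fourier integrals goes back to \cite{CK,OSTTW}.

We do not prove global existence, and our results say nothing about $d=1$ or about data with no lower bound on their spectrum.
We do not claim that the exponent $1/3$ is optimal; the heuristic argument above suggests $2$.
It would be very interesting to know whether almost every thick datum gives a global solution.

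\section{Complex variables and test oscillators}\label{sec:var}

Let $u$ be a solution on $[0,T]$. Its energy $E=\|\pa_tu\|_0^2+\|u\|_1^2+\frac12\|u\|_1^4$ is constant.
We fix $\sigma\ge3$ and $E_0>0$, and we assume that $E\le E_0$.
The constants denoted by $C$, or implied by $\lesssim$, depend only on $\sigma$ and $E_0$.

\subsection{Complex variables and Pohozaev's energy}

The wave speed $\gamma:=(1+\|u\|_1^2)^{1/2}$ satisfies $1\le\gamma\le\sqrt{1+E_0}$.
We use the time variable $\tau=\int_0^t\gamma$, and a dot denotes $\pa_\tau$.
As in the diagonalization of \cite{BH1}, the variables
\[
z_k:=\gamma^{1/2}\lambda_k\la u,\varphi_k\ra+i\gamma^{-1/2}\la\pa_tu,\varphi_k\ra
\]
solve the equation
\begin{equation}\label{z}
\dot z=-i\lambda z+q\bar z,\qquad q:=\frac{\dot\gamma}{2\gamma},
\end{equation}
with $\lambda=\lambda_k$.
To a solution of \eqref{z} we associate its \emph{spin} $(n,a,b):=(|z|^2,\Re z^2,\Im z^2)$, which satisfies
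\begin{equation}\label{spin}
\dot n=2qa,\qquad\dot a=2\lambda b+2qn,\qquad\dot b=-2\lambda a .
\end{equation}
Let $\bs_k=(n_k,a_k,b_k)$ be the spin of $z_k$. Then
\[
\sum_k\lambda_k^{2s-2}n_k=\gamma\|u\|_s^2+\gamma^{-1}\|\pa_tu\|_{s-1}^2,
\]
and in particular $\sum_kn_k\lesssim1$. Since $\pa_t\|u\|_1^2=\sum_k\lambda_kb_k$, we also have
\begin{equation}\label{self}
4\gamma^3q=\sum_k\lambda_kb_k .
\end{equation}
We define
\[
\mH:=\sum_k\lambda_kn_k,\qquad I:=\sum_k\lambda_k^2n_k+2\gamma^3q^2 .
\]
The series $\sum_k\lambda_k^2n_k$ converges uniformly in time, because $(u,\pa_tu)$ is continuous in $H^2_0\times H^1_0$.
This justifies all the termwise differentiations below.

\begin{lemma}\label{lem:I}
The energy $I$ is comparable to $\|u\|_2^2+\|\pa_tu\|_1^2$, and
\[
\dot I=-12\gamma^3q^3,\qquad 4|q|\le\mH\le I,\qquad|\dot q|\le4I .
\]
\end{lemma}

\begin{proof}
By \eqref{self}, $4|q|\le\mH$. Moreover $\mH^2\le(\sum n_k)(\sum\lambda_k^2n_k)$, which gives the first statement.
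Let $S=\sum\lambda_k^2a_k$. Differentiating \eqref{self} and using $\dot\gamma=2\gamma q$, we find $\dot q=-S/(2\gamma^3)-6q^2$.
Thus $|\dot q|\le4I$, and $\dot I=2qS+12\gamma^3q^3+4\gamma^3q\dot q=-12\gamma^3q^3$.
\end{proof}

\subsection{Test oscillators and the trace formula}

We now regard $q$ as a given function and $\lambda$ as a free parameter.
In the coordinates $(\Re z,\Im z)$, the fundamental matrix $M(\lambda,\tau)$ of \eqref{z} solves
\[
\dot M=\begin{pmatrix}q&\lambda\\-\lambda&-q\end{pmatrix}M,\qquad M(\lambda,0)=\mathrm{Id}.
\]
It has determinant one, it is real for real $\lambda$, and it extends to an entire function with
\begin{equation}\label{type}
\|M(\zeta,\tau)\|\le\exp\Big(\tau|\Im\zeta|+\int_0^\tau|q|\Big).
\end{equation}
The matrices $M(\lambda,\tau)$ and $M(-\lambda,\tau)$ are conjugate by $\mathrm{diag}(1,-1)$.

For real $\lambda$, let $\bs(\lambda,\tau)=(n,a,b)$ be the solution of \eqref{spin} with initial value $\be:=(1,0,0)$.
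It is the average of the spins of the two columns of $M$, so $n\le\|M\|^2\le2n$.
Also, $n^2-a^2-b^2=1$ by \eqref{spin}. We define the \emph{amplification}
\[
G(\lambda,\tau):=\log\frac{1+n(\lambda,\tau)}2\ge0 .
\]

\begin{lemma}\label{lem:G}
Let $\Gamma:=\sup_{[0,\tau]}|q|+\int_0^\tau|\dot q|$. Then:
\begin{itemize}
\item[(i)] $\int_0^\infty G(\lambda,\tau)\,d\lambda=\frac\pi2\int_0^\tau q^2$;
\item[(ii)] $\|M(\lambda,\tau)\|\le Ce^{C|\lambda|\tau}$ for real $\lambda$;
\item[(iii)] $n(\lambda,\tau)-1\le3\Gamma^2/\lambda^2$ for $\lambda>2\Gamma$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) We recall the classical argument. For $\Im\zeta\ge0$ let
\[
\dot A=qB,\qquad\dot B=2i\zeta B+qA,\qquad A(0)=1,\quad B(0)=0 .
\]
Then $\pa_\tau(|A|^2-|B|^2)=4|B|^2\,\Im\zeta$, so $1\le|A|\le\exp\int_0^\tau|q|$.
For real $\zeta=\lambda$, the solutions of \eqref{z} are $e^{-i\lambda\tau}Az(0)+e^{i\lambda\tau}\overline{B\,z(0)}$. Hence $n=|A|^2+|B|^2=2|A|^2-1$ and $G=2\log|A|$.

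The function $\log|A|$ is bounded and harmonic, so it is the Poisson integral of its boundary values.
By monotone convergence, $y\log|A(iy)|\to\frac1{2\pi}\int_\R G\,d\lambda$ as $y\to+\infty$.
On the other hand, for $\zeta=iy$ we have $B(\tau)=\int_0^\tau e^{-2y(\tau-\tau')}qA\,d\tau'$.
Thus $A=1+O(1/y)$ and $2yB\to q$ boundedly on $(0,\tau]$, so that $y(A-1)\to\frac12\int_0^\tau q^2$.
Since $G$ is even in $\lambda$, (i) follows.

(ii) With $P=\mathrm{diag}(\gamma^{1/2},\gamma^{-1/2})$, the matrix $P^{-1}M$ solves a linear system whose coefficient matrix has norm $|\lambda|\gamma$.

(iii) By \eqref{spin}, $\dot n=-q\dot b/\lambda$. Let $h=\sup_{[0,\tau]}(n-1)$, so that $b^2\le h(h+2)$.
An integration by parts gives $h\le(\Gamma/\lambda)\sqrt{h(h+2)}$, that is, $h\le2\Gamma^2/(\lambda^2-\Gamma^2)$.
\end{proof}

\section{Bound on the amplification}\label{sec:amp}

Both theorems follow from one a priori estimate. Given a large number $R$, we set
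\[
L:=\log R,\qquad\rho:=R^{3\sigma},\qquad N:=\rho^{27}.
\]
Let $L\le\Lambda\le R$, $\delta>0$ and $1\le\gamma_0\le\sqrt{1+E_0}$. We consider the following assumptions.
\begin{itemize}
\item[(A1)] $T\le R$ and $\|\alpha\|_2+\|\beta\|_1\le R$.
\item[(A2)] For every $\lambda\in[\rho,N]$ there is $\nu\in[\lambda,\lambda+R^{-3}]$ with $\Theta_\nu(\alpha,\beta)\ge e^{-\Lambda}$.
\item[(A3)] For all $t\in[0,T]$ one has $|\gamma-\gamma_0|\le\delta$ and $\sum_{\lambda_k>R}n_k\le\delta$.
\end{itemize}

\begin{proposition}\label{prop}
There are $R_*,c_*>0$, depending only on $\sigma$ and $E_0$, with the following property. Let $u$ be a solution on $[0,T]$ with $E\le E_0$, satisfying {\rm(A1)--(A3)}. If
\begin{equation}\label{small}
R\ge R_*,\qquad\delta\Lambda L^5\le c_*,
\end{equation}
then, for all $s\ge2$ and $t\in[0,T]$,
\begin{equation}\label{apriori}
\|u(t)\|_s+\|\pa_tu(t)\|_{s-1}\lesssim\|\alpha\|_s+\|\beta\|_{s-1}+N^{s-1}.
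\end{equation}
\end{proposition}

The proof is a continuity argument, completed in Section \ref{sec:proof}.
Until then we assume (A1)--(A3) and \eqref{small}, with $R_*$ large and $c_*$ small, and we fix $\tau_1\in(0,\tau(T)]$ such that
\begin{equation}\label{boot}
I(\tau)\le\rho^9\qquad\text{for all }\tau\in[0,\tau_1].
\end{equation}
Note that $\tau_1\lesssim R$ and $\log N\lesssim L$.
The next lemma is the only place where (A2) is used.

\begin{lemma}\label{lem:amp}
For all $\tau\in[0,\tau_1]$ one has $\|M(\lambda,\tau)\|\le2$ for real $|\lambda|\ge N$, and
\[
\int_0^{\rho^2}G\,d\lambda+\int_N^\infty G\,d\lambda\lesssim\rho^4R,
\qquad\quad
G(\lambda,\tau)\lesssim\Lambda\quad\text{for }\rho^2\le\lambda\le N .
\]
\end{lemma}

\begin{proof}
By Lemma \ref{lem:I} and \eqref{boot}, $\Gamma\lesssim\rho^9R$. The first two statements then follow from Lemma \ref{lem:G}(ii),(iii), since $G\le2\log\|M\|$ and $G\le(n-1)/2$.
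We prove the last one, treating the two columns of $M$ in turn.

\emph{First column.} Let $F(\zeta)\in\C^2$ be the first column of $M(\zeta,\tau)$.
Suppose that $\Theta_\nu\ge e^{-\Lambda}$. Then there is a real normalized eigenfunction $\varphi$ of frequency $\nu$ with $\la\beta,\varphi\ra=0$ and $\la\alpha,\varphi\ra\ge e^{-\Lambda}$.
The complex variable associated with $\varphi$ solves \eqref{z}, and its initial value is real and at least $e^{-\Lambda}$. By conservation of energy it stays bounded. Therefore
\begin{equation}\label{sample}
|F(\nu)|\lesssim e^\Lambda .
\end{equation}

To pass from these samples to all frequencies, we use the weight
\[
\omega(\zeta):=\Re\frac{iR^2\rho^2}{\zeta+i\rho},\qquad\Im\zeta\ge0 .
\]
It is positive, bounded and $R^2$-Lipschitz, and $\omega(x)=R^2\rho^3/(x^2+\rho^2)$ for real $x$.
Let $F_*:=\sup_{x\in\R}|F(x)|e^{-\omega(x)}$, which is finite by \eqref{type}.
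The function $F(\zeta)\exp\big(i\tau\zeta-iR^2\rho^2/(\zeta+i\rho)\big)$ is bounded and holomorphic in the upper half-plane. By the Phragm\'en--Lindel\"of principle and the identity $F(\bar\zeta)=\overline{F(\zeta)}$,
\[
|F(x\pm iy)|\le F_*\,e^{\tau y+\omega(x+iy)}\qquad(y\ge0).
\]
Cauchy's estimate on discs of radius $R^{-2}$ now gives $|F'(x)|\lesssim R^2F_*e^{\omega(x)}$ for real $x$.
Together with (A2) and \eqref{sample}, this yields
\[
|F(x)|e^{-\omega(x)}\lesssim e^\Lambda+R^{-1}F_*\qquad\text{for }\rho\le x\le N .
\]
For $0\le x\le\rho$ the left-hand side is $\lesssim1$, by Lemma \ref{lem:G}(ii) and because $\omega(x)\ge R^2\rho/2$. For $x\ge N$ it is at most $2$. It is also even in $x$.
Hence $F_*\lesssim e^\Lambda$ if $R$ is large. Since $\omega(x)\le1$ for $x\ge\rho^2$, we obtain
\begin{equation}\label{col1}
|F(\lambda)|+|F'(\lambda)|\lesssim R^2e^\Lambda\qquad\text{for }\lambda\ge\rho^2,\ \ \tau\le\tau_1 .
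\end{equation}

\emph{Second column.} For real $\lambda\ge\rho^2$, let $z$ and $\tilde z$ be the solutions of \eqref{z} with initial values $1$ and $i$. They are the two columns of $M$, and $\Im(\bar z\tilde z)=1$.
A direct computation gives
\[
\pa_\tau\,\Im(\bar z\,\pa_\lambda z)=-|z|^2,\qquad\pa_\tau(\tilde z/z)=-2iq/z^2 .
\]
Since $|q|\le N$, we have $|z|\ge1/3$ for $\tau\le1/N$.
For larger $\tau$, the first identity gives $|z|\,|\pa_\lambda z|\ge\int_0^\tau|z|^2\ge1/(9N)$.
By \eqref{col1}, it follows that $e^{-C\Lambda}\le|z|\le e^{C\Lambda}$ on $[0,\tau_1]$.
The second identity then gives $|\tilde z|\le e^{C\Lambda}$, with a larger $C$. Thus $G\le2\log\|M\|\lesssim\Lambda$.
\end{proof}

\section{Estimates in \texorpdfstring{$p$}{p}-variation}\label{sec:pvar}

The source term of the Lax equation will be
\begin{equation}\label{f}
f:=\big((\gamma/\gamma_0)^3-1\big)q .
\end{equation}
By (A3), $|f|\lesssim\delta|q|$. We have no useful bound for the $L^1$ norm of $f$, so we must exploit its oscillations.

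Define $p\in(1,2)$ by $\frac1p=\frac12+\frac1L$. For a $C^1$ function $X$ on an interval $J$, let
\[
V_J(X):=\sup\Big(\sum_i|X(t_{i+1})-X(t_i)|^p\Big)^{1/p},
\]
where the supremum is over all partitions of $J$.
This is a seminorm. It depends continuously on the endpoints of $J$, and $V_J(X)^p$ is superadditive in $J$.
Young's inequality \cite{Y} states that, if $t_0$ is the left endpoint of $J$,
\[
\Big|\int_J(Z-Z(t_0))\,dX\Big|\le C\Big(\sum_{k\ge1}k^{-2/p}\Big)V_J(Z)V_J(X)
\]
with an absolute constant $C$. The series is $O(L)$. Therefore the primitive of $Z\,dX$ satisfies
\begin{equation}\label{young}
V_J\Big(\int Z\,dX\Big)\lesssim\Big(\sup_J|Z|+L\,V_J(Z)\Big)V_J(X).
\end{equation}

For a real continuous function $g$ and $\mu\in\R$, let $X^g_\mu(\tau):=\int_0^\tau g(\tau')e^{2i\mu\tau'}d\tau'$. We define
\[
\xi(\mu):=V_{[0,\tau_1]}(X^q_\mu),\qquad\eta(\mu):=V_{[0,\tau_1]}(X^f_\mu),
\]
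and we write $\|g\|$ for the norm of $L^2(0,\tau_1)$.

\begin{lemma}\label{lem:RM}
One has $\int_0^N\xi^2\,d\mu\lesssim L^2\|q\|^2$ and $\int_0^N\eta^2\,d\mu\lesssim\delta^2L^2\|q\|^2$.
\end{lemma}

\begin{proof}
We use the dyadic argument of Rademacher and Menshov.
Let $\mathcal D_i$ be the partition of $[0,\tau_1]$ into $2^i$ equal intervals, and let $i_*\ge0$ be the least integer with $2^{-i_*}\tau_1\le1/N$. Then $i_*\lesssim L$.
Every subinterval of $[0,\tau_1]$ is a nonoverlapping union of at most two elements of each $\mathcal D_i$, $i\le i_*$, and of at most two pieces, each contained in an element of $\mathcal D_{i_*}$.
By Minkowski's inequality,
\[
V_{[0,\tau_1]}(X^g_\mu)\lesssim\sum_{i=0}^{i_*}\Big(\sum_{J\in\mathcal D_i}\Big|\int_Jg\,e^{2i\mu\tau}d\tau\Big|^p\Big)^{1/p}
+\Big(\sum_{J\in\mathcal D_{i_*}}\Big(\int_J|g|\Big)^p\Big)^{1/p}.
\]
Each $\ell^p$ norm is at most $2^{i_*/L}\lesssim1$ times the corresponding $\ell^2$ norm.
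Hence the last term is $\lesssim N^{-1/2}\|g\|$. By Plancherel's theorem, each of the other $i_*+1$ terms has norm $\lesssim\|g\|$ in $L^2(d\mu)$.
We conclude by taking $g=q$ and $g=f$.
\end{proof}

\begin{lemma}\label{lem:osc}
Let $\zeta=\mu+iy$ with $y\ge0$, and let $\tau'\le\tau_1$. Let $v=(v_0,v_1,v_2):[0,\tau']\to\C^3$ satisfy $|v|\le4$ and
\begin{equation}\label{v}
\dot v_0=2qv_1,\qquad\dot v_1=2\zeta v_2+2qv_0+2g,\qquad\dot v_2=-2\zeta v_1 .
\end{equation}
Write $\xi=\xi(\mu)$ and $\eta=\eta(\mu)$.
\begin{itemize}
\item[(i)] If $g=f$ and $\eta\le1$, then $\big|\int_0^{\tau'}fv_1\big|\lesssim(L+L^2\xi)\eta$, uniformly in $y$.
\item[(ii)] If $g=0$, $y=0$ and $v(0)=\be$, then $\big|\int_0^{\tau'}fv_1\big|\lesssim L^2\xi\eta$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $X=X^q_\mu$, $Y=X^g_\mu$, $\Phi=e^{2i\mu\tau}(v_1+iv_2)$ and $\Psi=e^{-2i\mu\tau}(v_1-iv_2)$. System \eqref{v} becomes
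\[
d\Phi=2y\Phi\,d\tau+2v_0\,dX+2\,dY,\qquad
d\Psi=-2y\Psi\,d\tau+2v_0\,d\bar X+2\,d\bar Y,
\]
together with $dv_0=\Phi\,d\bar X+\Psi\,dX$.

Fix a subinterval $J=[t_0,t_1]$. Write $d\Psi=-2y\Psi\,d\tau+dZ$ with $Z(t_0)=0$, and extend $Z$ by zero to the left of $J$. On $J$ we have
\[
\Psi(\tau)=e^{-2y(\tau-t_0)}\Psi(t_0)+Z(\tau)-\int_0^\infty2ye^{-2yr}Z(\tau-r)\,dr .
\]
The last term vanishes if $y=0$, and otherwise it is an average of translates of $Z$.
Hence $V_J(\Psi)\le\mathbf 1_{y>0}|\Psi(t_0)|+2V_J(Z)$.
The same argument with time reversed applies to $\Phi$.
Setting $\mathcal V_J=V_J(\Phi)+V_J(\Psi)$, we get from \eqref{young}
\begin{align*}
\mathcal V_J&\lesssim\mathbf 1_{y>0}+\big(1+L\,V_J(v_0)\big)V_J(X)+V_J(Y),\\
V_J(v_0)&\lesssim(1+L\mathcal V_J)V_J(X).
\end{align*}
Suppose that $L\,V_J(X)\le\theta$, where $\theta$ is a small constant.
Inserting the second inequality into the first gives $\mathcal V_J\lesssim1+\theta^2\mathcal V_J$.
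Thus $\mathcal V_J\lesssim1$ and $V_J(v_0)\lesssim1$. In case (ii), the first inequality then improves to $\mathcal V_J\lesssim L\,V_J(X)$.

By superadditivity, $[0,\tau']$ can be divided into $k\le1+(L\xi/\theta)^p$ such intervals.
Take any partition of $[0,\tau']$. The increments of $\Phi,\Psi$ that lie inside one of these intervals have $p$-th powers with sum $O(k)$.
There are fewer than $k$ other increments, and each is $O(1)$ because $|v|\le4$.
Hence $\mathcal V_{[0,\tau']}\lesssim k^{1/p}\lesssim1+L\xi$.

In case (ii) we have $\mathcal V_{[0,\tau']}\lesssim L\xi$: use a single interval if $L\xi\le\theta$, and the last bound otherwise.
In this case also $|\Phi|+|\Psi|\le\mathcal V_{[0,\tau']}$, since $\Phi(0)=\Psi(0)=0$.
Both statements now follow by applying \eqref{young} to
\[
2\int_0^{\tau'}fv_1\,d\tau=\int_0^{\tau'}\Phi\,d\overline{X^f_\mu}+\int_0^{\tau'}\Psi\,dX^f_\mu .\qedhere
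\]
\end{proof}

\section{The approximate Lax equation}\label{sec:lax}

For $\Im\zeta>0$ we define the \emph{Lax vector}
\begin{equation}\label{ell}
\ell(\zeta,\tau):=\be+\frac1{8\gamma_0^3}\sum_k\lambda_k\Big(\frac{\bs_k}{\lambda_k-\zeta}+\frac{\bs_k^-}{\lambda_k+\zeta}\Big),
\qquad\bs_k^-:=(n_k,a_k,-b_k).
\end{equation}
In components,
\[
(\ell_0-1,\ \ell_1,\ \ell_2)=\frac1{4\gamma_0^3}\sum_k\frac{(\lambda_k^2n_k,\ \lambda_k^2a_k,\ \lambda_k\zeta b_k)}{\lambda_k^2-\zeta^2}.
\]
By \eqref{spin}, $\dot\ell_0=2q\ell_1$ and $\dot\ell_2=-2\zeta\ell_1$.
Using $\lambda^3/(\lambda^2-\zeta^2)=\lambda+\lambda\zeta^2/(\lambda^2-\zeta^2)$, \eqref{self} and \eqref{f}, we also get
\[
\dot\ell_1=\frac1{2\gamma_0^3}\sum_k\lambda_kb_k+2\zeta\ell_2+2q(\ell_0-1)=2\zeta\ell_2+2q\ell_0+2f .
\]
Thus $\ell$ solves \eqref{v} with $g=f$.
Let $\la v,w\ra_*:=v_0w_0-v_1w_1-v_2w_2$ be the bilinear Lorentz form.
For $\zeta=\mu+iy$, and with $\bs=\bs(\mu,\tau)=(n,a,b)$, it follows that
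\begin{equation}\label{cons}
\pa_\tau\la\ell,\ell\ra_*=-4f\ell_1,\qquad
\pa_\tau\la\bs,\ell\ra_*=-2fa+2iy(b\ell_1-a\ell_2).
\end{equation}

Let $y_0:=N^{-2}$. We measure the presence of energy near the frequency $\mu$ by
\[
W(\mu,\tau):=\sum_k\frac{\lambda_kn_k(\tau)}{|\lambda_k-\mu-iy_0|}.
\]
This is continuous in $\tau$, and
\begin{equation}\label{intW}
\int_0^NW(\mu,\tau)\,d\mu\lesssim L\,\mH(\tau).
\end{equation}
Since $|\bs_k|=\sqrt2\,n_k$, we also have
\begin{equation}\label{ellW}
|\ell(\mu+iy,\tau)-\be|\le\tfrac12W(\mu,\tau)\qquad\text{for }\mu\ge0,\ y\ge y_0 .
\end{equation}

The following lemma is the core of the proof.
It says that energy cannot reach the frequency $\mu$ unless $f$ resonates with it.

\begin{lemma}\label{lem:good}
There is $c_1>0$, depending only on $\sigma$ and $E_0$, such that the following holds. If $\mu\in[\rho^2,N]$ and
\begin{equation}\label{good}
W(\mu,0)\le c_1/L,\qquad(L+L^2\xi(\mu))\,\eta(\mu)\le c_1/L,
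\end{equation}
then
\[
G(\mu,\tau_1)\lesssim W(\mu,0)+W(\mu,\tau_1)+L^2\xi(\mu)\eta(\mu)+N^{-1}.
\]
\end{lemma}

\begin{proof}
\emph{Step 1: $W(\mu,\tau)\le1/10$ on $[0,\tau_1]$.}
Initially $W\le1/20$, if $c_1$ is small. Suppose that $W\le1/10$ on $[0,\tau']$.
By continuity, it is enough to show that $W(\mu,\tau')\le1/20$.

Let $\zeta=\mu+iy$ with $y\ge y_0$. By \eqref{ellW}, $|\ell-\be|\le1/20$ on $[0,\tau']$.
Therefore \eqref{cons}, Lemma \ref{lem:osc}(i) and \eqref{good} give
\begin{equation}\label{det}
\big|\la\ell,\ell\ra_*(\zeta,\tau')-1\big|\lesssim W(\mu,0)+(L+L^2\xi)\eta\lesssim c_1/L .
\end{equation}
In the rest of this step, all quantities are evaluated at time $\tau'$.
The imaginary part of $\la\ell,\ell\ra_*$ controls the positive quantity
\[
U(y):=\sum_k\frac{y\,\lambda_kn_k}{(\lambda_k-\mu)^2+y^2}.
\]
Indeed, by (A3) and $\mu\ge\rho^2\ge R^2$, the terms with $\bs_k^-$ in \eqref{ell} are bounded by
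\[
\sum_k\frac{\lambda_kn_k}{\lambda_k+\mu}\le\sum_{\lambda_k>R}n_k+\frac R\mu\sum_kn_k\lesssim\delta+R^{-1}.
\]
The other terms contribute to $\Im\ell$ the vector $(8\gamma_0^3)^{-1}\sum_ky\lambda_k\bs_k/|\lambda_k-\zeta|^2$.
Moreover $\la\Re\ell,\bs_k\ra_*\ge n_k/2$, because $|\Re\ell-\be|\le1/20$. Hence
\[
\Im\la\ell,\ell\ra_*=2\la\Re\ell,\Im\ell\ra_*\ge\frac{U(y)}{8\gamma_0^3}-C(\delta+R^{-1}).
\]
By \eqref{det}, we get $U(y)\lesssim c_1/L+\delta+R^{-1}$ for all $y\ge y_0$.

For real $x$ one has $\int_{y_0}^\infty(x^2+y^2)^{-1}dy\ge(|x|+y_0)^{-1}\ge(\sqrt2\,|x-iy_0|)^{-1}$.
We apply this with $x=\lambda_k-\mu$, and we use $U(y)\le\mH/y$ for $y\ge N$. We obtain
\[
W(\mu,\tau')\le\sqrt2\int_{y_0}^\infty U(y)\,\frac{dy}y\lesssim c_1+\delta L+\frac LR+\frac\mH N .
\]
Here $\delta L\le c_*$ by \eqref{small}, and $\mH\le\rho^9$ by \eqref{boot}.
So $W(\mu,\tau')\le1/20$ if $c_1$, $c_*$ and $1/R_*$ are small enough.

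\emph{Step 2: comparison of the test oscillator with $\ell$.}
Let $\bs=\bs(\mu,\tau)$ and $\ell=\ell(\mu+iy_0,\tau)$.
Since $|\bs|\le\sqrt2\,n$, \eqref{ellW} gives $|\la\bs,\ell\ra_*-n|\le nW$.
Suppose that $n\le2$ on $[0,\tau']$. We integrate the second identity in \eqref{cons}, using Lemma \ref{lem:osc}(ii) for $v=\bs$ and the bound $y_0\tau_1\lesssim N^{-1}$. The result is
\begin{equation}\label{n}
n(\mu,\tau')\big(1-W(\mu,\tau')\big)\le1+W(\mu,0)+CL^2\xi\eta+CN^{-1}.
\end{equation}
By Step 1 and \eqref{good}, this implies $n(\mu,\tau')\le3/2$.
By continuity, $n\le2$ on all of $[0,\tau_1]$, so \eqref{n} holds at $\tau'=\tau_1$.
The lemma follows, because $G\le(n-1)/2$.
\end{proof}

We can now prove the precise form of \eqref{goal}. Let $\mH_*:=\sup_{[0,\tau_1]}\mH$.

\begin{lemma}\label{lem:L2}
One has $\|q\|^2\lesssim\rho^4R+\Lambda L^2\mH_*$.
\end{lemma}

\begin{proof}
Let $\mu\in[\rho^2,N]$. If \eqref{good} fails, then
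\[
1\lesssim L\,W(\mu,0)+L^3\xi\eta+L^4\eta^2,
\]
while $G(\mu,\tau_1)\lesssim\Lambda$ by Lemma \ref{lem:amp}.
If \eqref{good} holds, we use Lemma \ref{lem:good}. In both cases
\[
G(\mu,\tau_1)\lesssim\Lambda L\,W(\mu,0)+W(\mu,\tau_1)+\Lambda L^3\xi\eta+\Lambda L^4\eta^2+N^{-1}.
\]
We integrate over $[\rho^2,N]$, using \eqref{intW}, Lemma \ref{lem:RM} and the Cauchy--Schwarz inequality.
The remaining frequencies are controlled by Lemma \ref{lem:amp}.
By the trace formula, Lemma \ref{lem:G}(i), we get
\[
\|q\|^2\lesssim\rho^4R+\Lambda L^2\mH_*+\big(\delta\Lambda L^5+\delta^2\Lambda L^6\big)\|q\|^2 .
\]
By \eqref{small}, the last term can be absorbed in the left-hand side.
\end{proof}

\section{Proof of the theorems}\label{sec:proof}

\begin{proof}[Proof of Proposition \ref{prop}]
Assume \eqref{boot}, and let $I_*:=\sup_{[0,\tau_1]}I$.
We split the sum defining $\mH$ at $\lambda_k=R$. By (A3) and the Cauchy--Schwarz inequality,
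\[
\mH_*\lesssim R+(\delta I_*)^{1/2}.
\]
By (A1), $I(0)\lesssim R^2$. Lemmas \ref{lem:I} and \ref{lem:L2} then give
\[
I_*\lesssim R^2+\mH_*\|q\|^2\lesssim\rho^8R^2+\Lambda L^2\mH_*^2\lesssim\rho^8R^2+\delta\Lambda L^2I_*,
\]
where we used $\Lambda L^2\le\rho^8$.
By \eqref{small} the last term can be absorbed, so $I_*\le C\rho^8R^2\le\rho^9/2$ for large $R$.
Since $I$ is continuous and $I(0)\le\rho^9/2$, \eqref{boot} holds with $\tau_1=\tau(T)$.

By Lemma \ref{lem:amp}, $n_k(\tau)\le4n_k(0)$ whenever $\lambda_k\ge N$. Hence
\[
\sum_k\lambda_k^{2s-2}n_k(\tau)\le4\sum_k\lambda_k^{2s-2}n_k(0)+N^{2s-2}\sum_kn_k(\tau),
\]
which gives \eqref{apriori}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We take $c\le1/2$, so that $T\ge2$ forces $\e\le1$. Then $E\le2\e^2$.
Thus (A3) holds on the whole interval of existence, for every $R$, with $E_0=2$, $\gamma_0=1$ and $\delta=4\e^2$.

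Let $t\le T$ be a time in that interval. We apply Proposition \ref{prop} on $[0,t]$, with
\[
R=R_0+K+t,\qquad\Lambda=C_0L,
\]
where $C_0\ge1$ and $R_0\ge R_*$ depend only on $\sigma$. Assumption (A1) is clear.
For $\lambda\in[\rho,N]$ we have $\lambda\ge K$ and $\lambda^{-1/\sigma}\le R^{-3}$.
So \eqref{thick} gives a frequency $\nu\in[\lambda,\lambda+R^{-3}]$ with $\Theta_\nu\ge R^{-1}(2N)^{-\sigma}$.
This is (A2) if $C_0$ is large. We then choose $R_0$ so large that $\Lambda\le R$.

Since $2\le K\le T$, we have $L\lesssim\log T$, and therefore
\[
\delta\Lambda L^5\lesssim\e^2(\log T)^6=c^6 .
\]
Thus \eqref{small} holds if $c$ is small.
Since $N\le(K+t)^C$, estimate \eqref{apriori} gives \eqref{growth} at time $t$.
For $s=2$, this bound and the continuation criterion show that the solution exists on $[0,T]$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:large}]
Choose $E_0\ge B^2$, depending only on $B$, so that $E\le E_0$.
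Let $\gamma_0$ and $\vartheta_j$ be as in \eqref{prog}. Let $\mathcal M_j:=\Im(\overline{u_j}\,\pa_tu_j)$, which is constant because $\pa_{tt}u_j=-\gamma^2|j|^2u_j$.
For each $j$,
\begin{equation}\label{square}
\big|\pa_tu_j+i\gamma_0\vartheta_j|j|u_j\big|^2=|\pa_tu_j|^2+\gamma_0^2|j|^2|u_j|^2+2\gamma_0\vartheta_j|j|\mathcal M_j .
\end{equation}
Summing over $j$, we see that the quantity
\[
D:=\sum_j\big|\pa_tu_j+i\gamma_0\vartheta_j|j|u_j\big|^2+\tfrac12(\gamma^2-\gamma_0^2)^2
\]
equals $E+\frac12\|\alpha^*\|_1^4+2\gamma_0\sum_j\vartheta_j|j|\mathcal M_j$. Hence $D$ is conserved.
At $t=0$ we have $D\lesssim\e^2$ by \eqref{prog}. Therefore $|\gamma-\gamma_0|\lesssim\e$ at all times.
For $R\ge K^2$, \eqref{square} also gives
\[
\sum_{\lambda_k>R}n_k\lesssim D+\sum_{|j|>R}|j||\alpha_j||\beta_j|\lesssim\e^2+K^2R^{-2}\lesssim\e^2 .
\]
So (A3) holds with $\delta=C\e$.
We conclude as in the previous proof, with $R=R_0+K^2+t$. This time $\delta\Lambda L^5\lesssim\e(\log T)^6=c^6$.
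\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
In this proof the constants in (i) may depend on $(\alpha,\beta)$.

(i) If $(\alpha,\beta)$ is $(\sigma,K)$-thick and $\e\le1$, then $(\e\alpha,\e\beta)$ is $(\sigma,K/\e)$-thick.
For small $\e$, Theorem \ref{thm:main} applies and bounds the $H^2_0\times H^1_0$ norm by $(\e^{-1}+t)^C$ up to time $\exp(c\,\e^{-1/3})$.
By Lemma \ref{lem:I} and $\mH^2\lesssim\e^2I$, we have $|\dot I|\lesssim\e^3I^{3/2}$.
So the norm is $O(\e)$ for $t\le c\,\e^{-4}$, as in \cite{BH1}.
For $t\ge c\,\e^{-4}$ we have $\e^{-1}\lesssim t^{1/4}$, and the bound in (i) follows with a larger $C$.

(ii), (iii) Let $h>0$, $K\ge64$ and $\sigma=m+4$.
Each frequency $\nu=|j|$ has multiplicity at least two. Choose two basis functions $\varphi_k,\varphi_{k'}$ with frequency $\nu$, and a unit vector $\varphi$ in their span that is orthogonal to $\beta$.
Then $\Theta_\nu(\alpha+h\chi,\beta)\ge|\la\alpha+h\chi,\varphi\ra|$, and the random variable $\la\alpha+h\chi,\varphi\ra$ has a density bounded by $\sqrt2\,\nu^m/h$. Thus
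\[
\mathbb P\big(\Theta_\nu(\alpha+h\chi,\beta)<K^{-1}\nu^{-\sigma}\big)\le\frac{2\sqrt2}{hK}\,\nu^{-4}.
\]
Since $\nu^2$ is a positive integer, the sum over all frequencies is at most $5/(hK)$.
By Remark \ref{rem:dim}, the pair $(\alpha+h\chi,\beta)$ is $(\sigma,K)$-thick with probability at least $1-5/(hK)$.

Taking $h=1$ and letting $K\to\infty$ proves (ii).
For (iii), take $K=T$ and $h=T^{-1/2}$. Then $h\|\chi\|_2\le\e$ for small $\e$, and we apply Theorem \ref{thm:main} with $2\e$ in place of $\e$.
\end{proof}

\begin{proof}[Proof of Remark \ref{rem:smooth}]
Take $R=\exp(c\,\e^{-2/(\kappa+5)})$, which exceeds $1/\e$ for small $\e$.
For the data $(\e\alpha,\e\beta)$, assumptions (A1)--(A3) hold on any interval of existence contained in $[0,R]$, with $\gamma_0=1$, $\delta=C\e^2$ and $\Lambda=CL^\kappa$.
Here $C$ may depend on $(\alpha,\beta)$ and $\kappa$.
Then $\delta\Lambda L^5\le C^2c^{\kappa+5}$, and Proposition \ref{prop} applies if $c$ is small.
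\end{proof}

\end{document}
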